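\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,paralist,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\bl}{bl}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Dih}{\mathrm{Dih}_8}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
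\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\tbG}{\widetilde{\mathbf{G}}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tD}{\widetilde{\Delta}}
\newcommand{\ts}{\tilde{s}}
\newcommand{\ty}{\mathsf}

\begin{document}

\title{Equivariant bijections between irreducible Brauer characters and weights for all finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the numerical form of the blockwise Alperin weight conjecture implies the inductive blockwise Alperin weight condition for every finite simple group.
Combined with the recent proof of the numerical form, this gives for every finite group and every prime a blockwise bijection between irreducible Brauer characters and weights which is equivariant under all automorphisms and induces block isomorphisms of character triples.
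No assumption on decomposition matrices is made.
\end{abstract}

\section{Introduction}

Fix a prime $\ell$.
A weight of a finite group $G$ is a pair $(Q,\psi)$, where $Q$ is an $\ell$-subgroup and $\psi$ is an irreducible character of $N_G(Q)/Q$ of defect zero.
It belongs to the block $\bl(\psi)^G$.
We write $\cW(B)$ for the set of $G$-classes of weights belonging to a block $B$.
The blockwise Alperin weight (BAW) conjecture \cite{Al87} reads as follows.

\begin{conjecture}[Alperin]
Every $\ell$-block $B$ of a finite group satisfies $|\IBr(B)|=|\cW(B)|$.
\end{conjecture}

Following Navarro and Tiep \cite{NT11}, Sp\"ath \cite{Sp13} derived this conjecture from a stronger statement on simple groups, the inductive blockwise Alperin weight (iBAW) condition.
It asks for an equivariant bijection which also respects Clifford theory and the blocks of overgroups.
For $\Sp_{2n}(q)$ with $q$ and $\ell$ odd, C.~Li constructed an equivariant bijection \cite{Li19} and later verified the iBAW condition \cite{Li21}, in both cases assuming that the decomposition matrix is unitriangular.
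B.~Zhang \cite{Zh26} removed this assumption and settled types $\ty B$ and $\ty C$ and the sporadic groups at all primes.
The condition is also known in defining characteristic \cite[Theorem~C]{Sp13}, in type $\ty A$ \cite{FLZ23}, and for several other families.
To our knowledge it has remained open in general for types $\ty D_n$, ${}^2\ty D_n$, $\ty E_6$, ${}^2\ty E_6$, $\ty E_7$ and $\ty E_8$.

Recently the conjecture itself, as an equality of numbers, was proved for all finite groups and all primes in \cite{OA26}.
Our first result recovers the inductive condition from this equality.
It is a converse to Sp\"ath's reduction theorem.

\begin{mainthm}\label{main1}
If the BAW conjecture holds at $\ell$ for all finite groups, then every finite non-abelian simple group satisfies the iBAW condition at $\ell$.
Hence, by \cite{OA26}, the iBAW condition holds for all simple groups and all primes.
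\end{mainthm}

The reduction theorem of Mart\'inez, Rizo and Rossi then extends the equivariant bijection of \cite{Li19} to every finite group and proves \cite[Conjecture~B]{MRR26}.

\begin{mainthm}\label{main2}
Let $G\unlhd\Gamma$ be finite groups and let $B$ be an $\ell$-block of $G$.
There is a $\Gamma_B$-equivariant bijection $\Omega:\IBr(B)\to\cW(B)$ such that
$$(\Gamma_\varphi,G,\varphi)\succeq_b(N_\Gamma(Q)_\psi,N_G(Q),\psi)$$
whenever $(Q,\psi)\in\Omega(\varphi)$.
In particular, there is an $\Aut(G)$-equivariant, block-preserving bijection between the irreducible Brauer characters and the classes of weights of $G$.
\end{mainthm}

Here $\succeq_b$ is block isomorphism of modular character triples.
Two of our inputs are recent preprints, and only their statements are used: \cite{OA26}, and the Brauer $A(\infty)$ condition of Feng and Wu \cite{FW26}.
The implication in Theorem~\ref{main1} is independent of \cite{OA26}.

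\paragraph{}
The idea is to apply the BAW conjecture to many auxiliary groups.
This counts the weights fixed by an $\ell$-hypoelementary group of automorphisms.
It also counts those fixed by two commuting $\ell'$-automorphisms, each weighted by its obstruction to extension.
In general these numbers do not determine a permutation action.
The Jordan reduction of Feng, Li and Zhang \cite{FLZ22} leaves only quasi-isolated blocks, and there the action on Brauer characters is so special that they do.
The one exception is a family in type $\ty E_6$, where we construct some weights directly.

The cancellation over chains goes back to Kn\"orr and Robinson \cite{KR89}.
The passage to a regular embedding is modelled on the criterion of Brough and Sp\"ath \cite{BS22}.
Conlon's theorem is used as a substitute for unitriangularity in \cite{Zh26,FW26}, and we use it in the same way.

\paragraph{}
Section~\ref{s:not} fixes notations and recalls the results we quote.
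Section~\ref{s:count} contains the fixed point counts, which are valid for all finite groups.
Sections~\ref{s:char} and~\ref{s:weight} treat the actions of automorphisms on characters and on weights of groups of Lie type.
The two theorems are proved in Section~\ref{s:equi}.

\section{Notations}\label{s:not}

\subsection{General notations}

Let $k$ be an algebraically closed field of characteristic $\ell$.
Weight characters are viewed as Brauer characters of $N_G(Q)$, and $\Br_Q$ is the Brauer homomorphism.
For a finite $A$-set $\cZ$ and $U\leqslant A$, the set of fixed points is $\cZ^U$.
The numbers $|\cZ^U|$ determine $\cZ$ up to isomorphism.

A group is \emph{$r$-hypoelementary} if it has a normal Sylow $r$-subgroup with cyclic quotient.
By Conlon's theorem \cite[Theorem~3.5.5]{Bou00}, the lattice $\mathbb Z\cZ$ determines $|\cZ^U|$ whenever $U$ is $r$-hypoelementary for some prime $r$.

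We call an $\fS_3$-set \emph{unsigned} if the sign character does not occur in its permutation character.
Equivalently, every point is fixed by a transposition.
In an unsigned set, a point fixed by a $3$-cycle is fixed by $\fS_3$.

\subsection{Block isomorphisms}\label{ss:iso}

Let $H\unlhd\Gamma$ and $A=\Gamma/H$.
For $a\in A$, let $C_a$ be the space of elements of $k\Gamma$ which are supported on the coset $a$ and commute with $H$.
We treat $\varphi\in\IBr(H)$ as the pair $(1,\varphi)$, so that Brauer characters and weights are both $H$-classes of pairs $z=(Q,\psi)$.

Let $\cP$ be a projective representation of $N_\Gamma(Q)_\psi$ associated with $\psi$.
Its factor set $\alpha$ is defined on the stabilizer $A_z$.
We say that $z$ \emph{extends} if $\cP$ can be chosen with $\alpha=1$.
For $a\in A_z$ and $c\in C_a$, the matrix $\cP(\Br_Q(c))$ is a scalar $\omega_\cP(c)$, and
\begin{equation}\label{e:omega}
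\omega_\cP(c)\,\omega_\cP(c')=\alpha(a,a')\,\omega_\cP(cc')\qquad(c\in C_a,\ c'\in C_{a'}).
\end{equation}
Since $Q$ acts trivially, one may replace $\Br_Q(c)$ here by the truncation of $c$ to $N_\Gamma(Q)$.
On $C_1=Z(kH)$, the map $\omega_\cP$ is the central character of the block of $z$.

For a Brauer character $x$ and a weight $y$, we write $x\approx y$ if $A_x=A_y$ and there are associated $\cP,\cP'$ with equal factor sets and $\omega_\cP=\omega_{\cP'}$.
By \cite[Lemmas~3.3 and~3.5]{MRR26}, this is the relation $\succeq_b$.
The conditions on centralizers in its definition are automatic, because $A_x=A_y$.

A block $b$ of $H$ is \emph{good in $\Gamma$} if there is a $\Gamma_b$-equivariant bijection $\Omega:\IBr(b)\to\cW(b)$ with $x\approx\Omega(x)$ for all $x$.
It is \emph{good} if it is good in every $\Gamma$.
By the butterfly theorem \cite[\S3]{Sp17}, it suffices to test one $\Gamma$ inducing all automorphisms of $H$.

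Let $Z\leqslant Z(H)$ be normal in $\Gamma$, and either an $\ell$-group or an $\ell'$-group.
If the block of $H/Z$ dominated by $b$ is good in $\Gamma/Z$, then $b$ is good in $\Gamma$, by inflation.
The converse holds if $Z$ is an $\ell'$-group, since $H$-class sums then map to non-zero multiples of class sums.
A simple group satisfies the iBAW condition if and only if all blocks of its universal $\ell'$-covering group are good \cite[Theorem~4.4]{Sp17}.

Let $b$ be $\Gamma$-stable, with idempotent $e_b$.
Following Dade \cite{Da73}, let $N\unlhd A$ consist of those $a$ for which $C_ae_b$ contains a unit $u_a$ of $k\Gamma e_b$.
It contains the image of $C_\Gamma(H)$.

\begin{lemma}\label{l:obs}
The group $N$ fixes $\IBr(b)$ and $\cW(b)$ pointwise.
Let $x\in\IBr(b)$ and $y\in\cW(b)$ have the same stabilizer $U$.
\begin{compactenum}[(1)]
\item If $U/N$ is $\ell$-hypoelementary, then $x\approx y$.
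\item If $\cP,\cP'$ are extensions of $x,y$, then $\chi(a)=\omega_\cP(u_a)/\omega_{\cP'}(u_a)$ is a linear character of $N/[N,U]$.
If $\chi$ is trivial on $N\cap[U,U]$, then $x\approx y$.
\end{compactenum}
\end{lemma}

\begin{proof}
Let $(Q,\psi)$ belong to $b$ and let $a\in N$.
Then $\Br_Q(u_a)$ is a unit of $kN_\Gamma(Q)\Br_Q(e_b)$ which commutes with $N_H(Q)$ and is supported on $a\cap N_\Gamma(Q)$.
So this set is non-empty and acts on $kN_H(Q)\Br_Q(e_b)$ by inner automorphisms.
In particular it fixes $\psi$.

Take any associated $\cP,\cP'$, with factor sets $\alpha,\alpha'$.
If $\omega_\cP(c)\neq0$ for $c\in C_a$, then $c^{|A|}e_b$ is a unit of $Z(kHe_b)$ by \eqref{e:omega}, so $a\in N$.
The same holds for $\cP'$.
For $a\in N$ we have $C_ae_b=u_aZ(kHe_b)$.
Thus $\omega_\cP$ and $\omega_{\cP'}$ vanish on $C_a$ for $a\notin N$, and differ by the factor $\chi(a)$ on $C_a$ for $a\in N$.

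Let $\widehat U$ be the central extension of $U$ by $k^\times$ with a section $a\mapsto[a]$ whose factor set is $\alpha/\alpha'$.
By \eqref{e:omega}, the elements $\chi(a)^{-1}[a]$, $a\in N$, form a subgroup $\widehat N$.
Conjugating $\cP(u_a)$ and $\cP'(\Br_Q(u_a))$ by an element of $N_\Gamma(Q)_\psi$ shows that $\widehat N$ is normal.
A splitting of $\widehat U/\widehat N\to U/N$ gives a rescaling of $\cP'$ after which $\alpha=\alpha'$ and $\chi=1$.
In (1) a splitting exists, as $H^2(U/N,k^\times)=1$.
In (2), $\chi$ is a $U$-invariant linear character.
If it is trivial on $N\cap[U,U]$, we extend it to $U$ and multiply $\cP'$ by the extension.
\end{proof}

\subsection{Groups of Lie type}\label{ss:lie}

Let $\bG$ be simple and simply connected of type $\ty B_n$, $\ty C_n$ ($n\geqslant2$), $\ty D_n$ ($n\geqslant4$), $\ty E_6$ or $\ty E_7$, in characteristic $p\neq\ell$.
Let $F$ be a Frobenius map over $\mathbb F_q$, $q=p^f$, and $G=\bG^F$.
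\emph{We assume that $\Out(G)$ is not cyclic.}
Let $\Pi$ be the group of graph automorphisms.
Choose a regular embedding $\bG\leqslant\tbG$ to which $\Pi$ and the field automorphism $F_p$ extend \cite[\S2]{MS16}, and put
$$\tG=\tbG^F,\qquad D=\tG/GZ(\tG),\qquad E=C_{\langle F_p\rangle\times\Pi}(F)/\langle F\rangle .$$
Then $\Out(G)=D\rtimes E$ and $|D|=|Z(G)|$.
A block is \emph{quasi-isolated} if it lies in $\cE_\ell(G,s)$ for a semisimple $\ell'$-element $s$ whose centralizer lies in no proper Levi subgroup of $\bG^*$.

\begin{theorem}[{\cite[Theorem~1.3]{FW26}}]\label{t:FW}
Every $\tG$-orbit in $\IBr(G)$ contains a character $x$ such that $(\tG E)_x=\tG_xE_x$ and $x$ extends to $GE_x$.
\end{theorem}

Groups with exceptional Schur multiplier are excluded in \cite{FW26}.
Among ours these are $\ty D_4(2)$ and ${}^2\ty E_6(2)$, where $\Out(G)\cong\fS_3$ and the statement is immediate.
As noted in \cite{FW26}, their theorem supplies Assumption~5.3 of \cite{FLZ22}.
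This gives the following.

\begin{theorem}[{\cite[Theorem~5.7]{FLZ22}}]\label{t:FLZ}
Suppose that $G$ is the universal covering group of $G/Z(G)$.
Consider all quasi-simple groups $K=\mathbf K^{F'}$, where $\mathbf K$ is simple and simply connected in characteristic $p$ and its Dynkin diagram is a subdiagram of that of $\bG$.
If the quasi-isolated blocks of all such $K$, and the blocks of $K/O_\ell(K)$ that they dominate, are good, then $G/Z(G)$ satisfies the iBAW condition.
\end{theorem}

\section{Counting fixed points}\label{s:count}

\emph{From now on we assume the BAW conjecture at $\ell$ for all finite groups.}
Keep the notations of \S\ref{ss:iso}.
Let $e$ be a $\Gamma$-stable central idempotent of $kH$, and let $X$ and $Y$ be the sets of irreducible Brauer characters and of classes of weights in the blocks of $e$.

\subsection{Commuting pairs}

For commuting $a,a'\in A_z$ put $c_z(a,a')=\alpha(a,a')/\alpha(a',a)$, lifted to a complex root of unity.

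\begin{proposition}\label{p:pairs}
Let $A$ be an abelian $\ell'$-group generated by two elements.
For $z$ fixed by $A$, let $\kappa(z)$ be the sum of the $c_z(a,a')$ over all pairs generating $A$.
Then
$$\sum_{x\in X^A}\kappa(x)=\sum_{y\in Y^A}\kappa(y).$$
In particular:
\begin{compactenum}[(1)]
\item if $A$ is cyclic, then $|X^A|=|Y^A|$;
\item if all $x\in X^A$ extend, then $|X^A|\leqslant|Y^A|$, with equality if and only if all $y\in Y^A$ extend.
\end{compactenum}
\end{proposition}

\begin{proof}
Let $B\leqslant A$ have preimage $\Gamma_B$.
As $B$ is an $\ell'$-group, the weights of $\Gamma_B$ are the pairs $(Q,\hat\psi)$ with $\hat\psi$ lying over a weight character $\psi$ of $N_H(Q)$.
By Clifford theory, the number of Brauer characters or of classes of weights of $\Gamma_B$ over $z$ is the number of $\alpha$-regular elements of $B_z$.
This number is $|B_z|^{-1}\sum_{a,a'\in B_z}c_z(a,a')$.
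Summing over $B$-orbits, the BAW conjecture for $\Gamma_B$ gives
$$\sum_{a,a'\in B}\ \sum_{x\in X^{\langle a,a'\rangle}}c_x(a,a')=\sum_{a,a'\in B}\ \sum_{y\in Y^{\langle a,a'\rangle}}c_y(a,a').$$
By induction on $|B|$, the same holds when only the pairs generating $B$ are kept.
Finally, $z$ extends if and only if $c_z=1$.
So the real part of $\kappa(z)$ is at most the number of generating pairs, with equality exactly when $z$ extends.
\end{proof}

\subsection{Hypoelementary groups}

\begin{proposition}\label{p:hypo}
If $A$ is $\ell$-hypoelementary, then $|X^A|=|Y^A|$.
\end{proposition}

\begin{proof}
Let $P=K/H$ be the Sylow $\ell$-subgroup of $A$, and let $c$ generate $\Gamma/K$.
Let $\cF$ be the set of $\ell$-subgroups $R\leqslant K$ with $RH=K$.

\emph{Step 1: $|Y^A|$ is the number of $\Gamma$-stable classes of weights $(R,\chi)$ of $K$ which belong to $e$ and have $R\in\cF$.}

This is the Dade--Glauberman--Nagao correspondence; see \cite[\S4]{NT11}.
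Let $(Q,\psi)$ represent an element of $Y^P$.
The unique block of $N_K(Q)/Q$ covering $\psi$ has a defect group $R/Q$ complementing $N_H(Q)/Q$.
Its Brauer correspondent is a block of $N_K(R)/Q=R/Q\times N_H(R)/Q$, and amounts to a defect zero character $\chi$ of $N_K(R)/R$.
By Brauer's first main theorem the construction is reversible, with $Q=R\cap H$.
It is $\Gamma$-equivariant.
It respects $e$, because modulo $Q$ we have $\Br_R(e)=\Br_{R/Q}(\Br_Q(e))$.

\emph{Step 2.}
For $S\in\cF$, let $\mathfrak m(S)$ be the span of the $\ell$-regular class sums of $N_K(S)$ with defect group $S$.
We claim that
\begin{equation}\label{e:lower}
|X^A|=\sum_S\operatorname{tr}\bigl(c\mid\Br_S(e)\,\mathfrak m(S)\bigr),
\end{equation}
where $S$ runs over the $\Gamma$-stable $K$-classes in $\cF$ and $\operatorname{tr}$ is the Brauer character.

Let $\mathfrak z\subseteq kH$ be the span of the $\ell$-regular class sums.
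The reductions of the elements $\sum_{h\in H_{\ell'}}\varphi(h^{-1})h$, $\varphi\in\IBr(H)$, form a basis of $\mathfrak z$.
Each lies in the block of $\varphi$.
Hence $e\mathfrak z\cong kX$ as $kA$-modules, and $|X^A|$ is the trace of $c$ on the Brauer quotient $e\mathfrak z(P)$.

On the other hand, $\mathfrak z(P)$ has a basis formed by the $P$-stable $\ell$-regular classes of $H$.
These are the $\ell$-regular classes of $K$ with defect group in $\cF$.
Filter $\mathfrak z(P)$ by the order of the defect group.
The filtration is stable under $\Gamma$ and under multiplication by $e$.
The map $\Br_S$ identifies the graded piece belonging to the class of $S$ with $\mathfrak m(S)$, and it turns $e$ into $\Br_S(e)$.
Only the $\Gamma$-stable classes contribute to the trace, which proves \eqref{e:lower}.

\emph{Step 3.}
Let $L$ be either $\Gamma$ or the stabilizer $\Gamma_\xi$ of a chain $\xi=(R_0<\dots<R_n)$ in $\cF$.
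Put $e_L=e$ or $e_L=\Br_{R_n}(e)$ respectively.
If $LK=\Gamma$, let $\delta(L)$ be the difference $|X^A|-|Y^A|$ formed for $L\cap H\unlhd L$ and $e_L$.
Otherwise put $\delta(L)=0$.

We have $\delta(\Gamma_\xi)=0$ for every chain $\xi$.
Indeed, $R_0$ is normal in $L=\Gamma_\xi$ and $L\cap K=(L\cap H)R_0$.
So restriction identifies $\IBr(L\cap K)$ with $\IBr(L\cap H)$.
Also, the subgroup of any weight of $L\cap K$ contains $R_0$, and so lies in $\cF$.
By Step~1 the assertion is now Proposition~\ref{p:pairs}(1) for $L\cap K\unlhd L$.

By Steps 1 and 2,
$$\delta(L)=\sum_Sg(N_L(S),S),$$
where $S$ runs over the $L$-classes of members of $\cF$ contained in $L$.
The term $g(N_L(S),S)$ is zero unless $N_L(S)K=\Gamma$.
It is computed from $N_L(S)$, $S$ and the idempotent $\Br_S(e_L)$.

We check that this idempotent is determined by $M=N_L(S)\cap K$; compare \cite[\S3]{KR89}.
Let $h\in C_M(O_\ell(M))$ be $\ell$-regular.
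With $R_{-1}=1$, the groups $S$ and $C_{SR_i}(SR_{i-1})$ are normal $\ell$-subgroups of $M$.
Thompson's $A\times B$ lemma shows inductively that $h$ centralizes $SR_n$.
Now $e$ is supported on $\ell$-regular elements, and central idempotents of $kM$ are supported on $C_M(O_\ell(M))$.
So $\Br_S(e_L)$ is the truncation of $e$ to $C_M(O_\ell(M))$.
The same is clear for $L=\Gamma$.

For $S\in\cF$, the poset $\cF^S$ of members of $\cF$ normalized by $S$ is $N_\Gamma(S)$-equivariantly contractible, via $R\leqslant RS\geqslant S$.
The alternating sum of its sets of chains is therefore a single point in the Burnside ring of $N_\Gamma(S)$.
Summing over orbits of pairs $(\xi,S)$ in two ways gives
\begin{align*}
0=\sum_{\xi/\Gamma}(-1)^{n}\delta(\Gamma_\xi)
&=\sum_{S\in\cF/\Gamma}\ \sum_{\xi\subseteq\cF^S/N_\Gamma(S)}(-1)^ng(N_\Gamma(S)_\xi,S)\\
&=\sum_{S\in\cF/\Gamma}g(N_\Gamma(S),S)=\delta(\Gamma).\qedhere
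\end{align*}
\end{proof}

\begin{corollary}\label{c:hypo}
Let $A$ be arbitrary.
\begin{compactenum}[(1)]
\item $X$ and $Y$ have the same permutation character, hence the same kernel $A_0$.
\item If $U\leqslant A$ and $UA_0/A_0$ is $\ell$-hypoelementary, then $|X^U|=|Y^U|$.
\item A block $b$ of $H$ is good if $\Out(H)_b$ is $\ell$-hypoelementary.
\end{compactenum}
\end{corollary}

\begin{proof}
Cyclic groups are $\ell$-hypoelementary, which gives (1).
For (2), let $P$ be a Sylow $\ell$-subgroup of $U$.
By the Frattini argument, there is an $\ell'$-element $c\in N_U(P)$ with $P\langle c\rangle A_0=UA_0$.
Apply Proposition~\ref{p:hypo} to $P\langle c\rangle$.
For (3), part (2) gives an equivariant bijection, and Lemma~\ref{l:obs}(1) applies to it.
\end{proof}

\subsection{A criterion}

\begin{proposition}\label{p:crit}
Let $e=e_b$ for a block $b$.
Suppose that $A=ZA^+$, where $Z$ is cyclic, central and acts trivially on $X$, and $A^+$ is isomorphic to a subgroup of $\fS_4$.
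If every $x\in X$ extends and $|X^U|=|Y^U|$ for all $U\leqslant A$, then $b$ is good in $\Gamma$.
\end{proposition}

\begin{proof}
We first show that every $y\in Y$ extends.
It suffices to extend $y$ to a Sylow $r$-subgroup $R$ of $A_y$, for $r\neq\ell$ \cite[(8.11), (8.29)]{Na98}.
Let $\widehat R$ be the central extension of $R$ by $k^\times$ defined by $y$.
By Proposition~\ref{p:pairs}(2), commuting elements of $R$ have commuting lifts.
Now $R$ has an abelian subgroup $R_0$ of index at most $2$, and its preimage $\widehat R_0$ is abelian.
If $\widehat R=\langle\widehat R_0,g\rangle$, every element of $[\widehat R,\widehat R]$ has the form $[h,g]$ with $h\in\widehat R_0$.
Such an element lies in $k^\times$ only if it is trivial.
So $\widehat R$ splits.

Choose an equivariant bijection $X\to Y$, and let $x\mapsto y$ have stabilizer $U=Z(U\cap A^+)$.
We apply Lemma~\ref{l:obs}(2).
If $U$ has abelian Sylow $r$-subgroups, then transfer shows that $r$ does not divide the order of $(N\cap[U,U])/[N,U]$.
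So we may assume that $\ell$ is odd and that $U\cap A^+$ is $\fS_4$ or the dihedral group $\Dih$ of order $8$.
If $A^+=\fS_4$, then $N\cap[A,A]$ is trivial, the normal four-group, or the alternating group.
In each case $N\cap[U,U]\leqslant[N,U]$.

There remains the case where $A^+=\Dih$, $U=A$, and $[A,A]=\langle a_0\rangle\leqslant N$.
Let $H_1$ and $\Gamma_1$ be the preimages of $\langle a_0\rangle$ and $A^+$.
Choose $u=u_{a_0}$ with $u^2=e_b$.
For $z\in X^A\cup Y^A$ with extension $\cP$, the sign $\iota(z)=\omega_\cP(u)$ does not depend on $\cP$.
By Lemma~\ref{l:obs}(2), $x\approx y$ if $\iota(x)=\iota(y)$.

The two blocks of $H_1$ covering $b$ have idempotents $(e_b\pm u)/2$.
They are $\Gamma_1$-stable, since $x$ extends.
Each $z\in X\cup Y$ has a unique extension $z^+$ to $H_1$ in the first of them.
For $z$ fixed by $A$, this $z^+$ extends to $\Gamma_1$ if and only if $\iota(z)=1$.
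Hence $\kappa(z^+)=6\iota(z)$ for the four-group $\Gamma_1/H_1$.
Since $Z$ acts trivially, Proposition~\ref{p:pairs} gives
$\sum_{x\in X^A}\iota(x)=\sum_{y\in Y^A}\iota(y)$.
As $|X^A|=|Y^A|$, we can change the bijection on the fixed points so that it preserves $\iota$.
\end{proof}

\section{Actions of automorphisms on characters}\label{s:char}

We return to \S\ref{ss:lie}.
Let $\Lambda$ be the group of linear characters of $\tG/G$ of $\ell'$-order.
The group $\cA=\Lambda\rtimes E$ acts on the characters, blocks and weights of $\tG$, with $\Lambda$ acting by multiplication.

Fix a semisimple $\ell'$-element $\ts\in\tG^*$ with image $s\in G^*$.
\emph{We assume that $s$ is quasi-isolated or that $q=2$.}
Let $\cU=\cE(\tG,\ts)$, and let $\cA_s$ be its stabilizer in $\cA$.
Let $X_s$ and $Y_s$ be the sets of irreducible Brauer characters and of classes of weights of the blocks in $\cE_\ell(\tG,\ts)$.

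\subsection{Ordinary characters}

Let $\tD$ be the extended Dynkin diagram of $\bG^*$.
The group $\Aut(\tD)$ has order $2$ in types $\ty B$, $\ty C$ and $\ty E_7$.
It is $\fS_3$ in type $\ty E_6$, $\fS_4$ in type $\ty D_4$, and $\Dih$ in type $\ty D_n$ for $n\geqslant5$.
In type $\ty D$, let $\gamma_1$ and $\gamma_2$ be the transpositions of the two pairs of end nodes, and put $V=\langle\gamma_1,\gamma_2\rangle$.
For $n=4$ the division into pairs is to be chosen suitably.

\begin{lemma}\label{l:stab}
We have $\cA_s=\langle\sigma\rangle A^+$, where $\sigma$ is central and acts trivially on $\cU$, and $A^+$ embeds in $\Aut(\tD)$.
One of the following holds.
\begin{compactenum}[(a)]
\item $A^+$ acts on $\cU$ through a cyclic group.
\item $A^+=\fS_3$ and $\cU$ is unsigned.
\item $\bG$ has type $\ty D$, $\ell$ is odd, $V\leqslant A^+$ and $\cU^{\gamma_1\gamma_2}=\cU^V$.
If $A^+=\fS_4$, then $\cU$ is the set of subsets of a set with four elements.
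\item $\bG$ has type $\ty E_6$, $s$ has order $3$ and centralizer of type $\ty A_2^3$, and $A^+=\fS_3$ acts on $\cU=\Irr(\fS_3)^3$ by permuting the factors.
\end{compactenum}
\end{lemma}

\begin{proof}
Let $W$ be the Weyl group and $\widehat W=W\rtimes\Pi$, which contains the central element $-1$.
Conjugate $\ts$ geometrically into the reference torus of $\tbG^*$, on which $\langle F_p\rangle\times\widehat W$ acts.
Centralizers of semisimple elements of $\tbG^*$ are connected.
So $\cU$ is determined by the $W$-orbit of $\ts$, and the stabilizer of $\ts$ in $W$ is the Weyl group $W^\circ$ of $C^\circ_{\bG^*}(s)$.
Choose $w\in W$ such that $wF$ fixes $\ts$.

Let $\Sigma$ be the stabilizer of $s$ in $\langle F_p\rangle\times\widehat W$, taken modulo $W^\circ$.
An element of $\Sigma$ multiplies $\ts$ by some $z\in Z(\tbG^*)$ and has an image $\eta\in\langle F_p\rangle\times\Pi$.
It commutes with $wF$ if and only if $\eta$ commutes with $F$ and $z$ is $F$-stable.
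The duality $Z(\tbG^*)^F\cong\Irr(\tG/G)$ therefore gives
$$\cA_s\cong C_\Sigma(wF)/\langle wF\rangle .$$

Represent $s$ by a point of the fundamental alcove, as in \cite{Bo05}.
The walls through this point form a proper subset $J$ of $\tD$, which is a basis of the roots of $C^\circ_{\bG^*}(s)$.
The group $\widehat A=\widehat W_s/W^\circ$ is the stabilizer of the point in $\Aut(\tD)$.
Put $A^+=C_{\widehat A}(wF)$.

If $s$ is quasi-isolated, its order divides $4$ or $6$ \cite{Bo05}.
So one of the central elements $\pm F_p$ fixes $s$, and we call it $\sigma$.
Then $\Sigma=\langle\sigma\rangle\times\widehat A$ and $wF=\sigma^f\phi$ with $\phi\in\widehat A$.
If $s$ is not quasi-isolated, then $f=1$ and we put $\sigma=wF$.
In both cases $C_\Sigma(wF)=\langle\sigma\rangle\times A^+$.

Jordan decomposition identifies $\cU$ with the set of unipotent characters of type $(J,wF)$.
It is $\cA_s$-equivariant by \cite[Theorem~3.1]{CS13} and \cite[Theorem~7.1]{DM90}.
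Field automorphisms and the opposition involution fix all unipotent characters \cite[Theorem~2.5]{Ma08}.
So $\sigma$ acts trivially on $\cU$, and $A^+$ acts through its action on $J$.

Suppose that (a) fails.
In type $\ty E_6$ we then have $A^+=\fS_3$, and $J$ has type $\ty A_1^3$, $\ty A_1^4$, $\ty D_4$ or $\ty A_2^3$.
The last case is (d).
The others give (b): any three unipotent characters of $\ty A_1$ include two equal ones, and those of $\ty D_4$ form orbits of lengths $1$ and $3$ \cite[Theorem~2.5]{Ma08}.

In type $\ty D$, assume first that $J$ misses an end node.
Then $\widehat A$ acts on $J$ through a group of order at most $2$, unless $n=4$ and $J$ has type $\ty A_1^3$ or $\ty D_4$.
These two cases again give (b).

Assume now that $J$ contains all four end nodes.
Then $V\leqslant\widehat A$, and $\gamma_1\gamma_2$ gives an involution in the component group of $C_{\bG^*}(s)$.
So $s$ has even order, $p$ and $\ell$ are odd, and $s$ is quasi-isolated.
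If $\phi$ lies in $V$, for some division into pairs when $n=4$, then $V\leqslant A^+$.
In this case $\cU$ is a product $\cU_1\times\cU_2\times\cU_3$ in which $\gamma_i$ acts only on $\cU_i$, and we obtain (c).
Otherwise $A^+$ is $\langle\phi\rangle$ or $\langle\phi,\gamma_1\gamma_2\rangle$.
Since $\phi=\sigma^{-f}wF$ acts trivially on $\cU$, this would give (a).
\end{proof}

\subsection{Brauer characters}

\begin{lemma}\label{l:span}
Suppose that $\ell$ is odd or that $\bG$ has type $\ty D_4$ or $\ty E_6$.
Then the $\cA_s$-module $\C X_s$ is a quotient of $\C\,\cU$.
In cases (c) and (d), the lattices $\mathbb ZX_s$ and $\mathbb Z\,\cU$ are isomorphic.
\end{lemma}

\begin{proof}
Write $\chi^\circ$ for the restriction of $\chi$ to $\ell$-regular elements, extended by zero.
If $\ell$ is good, then $\cU$ is a basic set \cite{GH91}, and both assertions follow.

In general, let $\chi\in\cE(\tG,\ts t)$, where $t$ is an $\ell$-element commuting with $\ts$.
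We show that $\chi^\circ$ lies in the span of $\cU^\circ$.
Let $\mathbf L^*$ be the smallest Levi subgroup containing $C_{\tbG^*}(\ts t)$.
If $t$ is central in $\mathbf L^*$, then $\chi=\pm R_{\mathbf L}^{\tbG}(\hat t\zeta)$ with $\zeta\in\cE(\mathbf L^F,\ts)$.
Hence $\chi^\circ=\pm R_{\mathbf L}^{\tbG}(\zeta)^\circ$, as required.
Otherwise $t$ is a non-central isolated $\ell$-element of $\mathbf L^*$.
Under our hypothesis, $C_{\mathbf L^*}(t)$ then has type $\ty A_1^4$, $\ty A_1^2\ty A_3$, $\ty A_1\ty A_5$, $\ty A_2^3$ or $\ty A_2\ty A_5$.
So $C_{\tbG^*}(\ts t)$ has only components of type $\ty A$, and $\chi$ is uniform.
It remains to note that $R_{\mathbf T}^{\tbG}(\ts t)^\circ=R_{\mathbf T}^{\tbG}(\ts)^\circ$.

For the last assertion only (d) with $\ell=2$ is left.
Let $R_v$, $v\in W^\circ=\fS_3^3$, be the Deligne--Lusztig characters of the series $\cU$.
Up to signs, $\cU$ consists of the almost characters $R_\mu$, $\mu\in\Irr(W^\circ)$.
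We have $\langle R_v^\circ,R_{v'}\rangle=\langle R_v,R_{v'}\rangle/|\mathbf T_v^F|_\ell$, so the $R_\mu^\circ$ are linearly independent.
For $\chi$ as above,
$$\chi^\circ=\pm|W_t|^{-1}\sum_{v\in W_t}\nu(v)R_{vv_0}^\circ,$$
where $W_t\leqslant W^\circ$ is the Weyl group of $C_{\tbG^*}(\ts t)$, $\nu\in\Irr(W_t)$, and $v_0\in W^\circ$ centralizes $W_t$.
The coefficient of $R_\mu^\circ$ is, up to sign, the trace of $v_0$ on $\Hom_{W_t}(\nu,\mu)$.
This is a rational algebraic integer.
So $\cU$ is a basic set.
\end{proof}

Suppose now that $\ell\nmid|D|$, and let $H/G$ be the Hall $\ell'$-subgroup of $\tG/G$.
Then $\tG=H\times Z(\tG)_\ell$, and we identify the blocks, Brauer characters and weights of $\tG$ with those of $H$.
The group $\cA$ acts on the algebra $kH$, with $\lambda\in\Lambda$ acting by $h\mapsto\lambda(h)h$.

This action comes from group automorphisms.
Let $C\leqslant k^\times$ be a finite group containing the values of $\Lambda$.
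Let $\lambda$ act on $\widehat H=H\times C$ by $(h,c)\mapsto(h,\lambda(h)c)$.
The blocks of $\widehat H$ over the natural character of $C$ are identified with the blocks of $H$.
In this way Section~\ref{s:count} applies to the action of $\cA$, through $\widehat H\unlhd\widehat H\rtimes\cA$.

\begin{lemma}\label{l:ext}
Every $\tilde x\in\IBr(H)$ extends to its stabilizer in $\widehat H\rtimes\cA$.
\end{lemma}

\begin{proof}
Choose $x\in\IBr(G)$ below $\tilde x$ as in Theorem~\ref{t:FW}.
Let $\tau$ be a representation of $GE_x$ extending $x$, on a space $M$.
Restriction from $\tG$ to $G$ is multiplicity free \cite[Theorem~B]{Ge93}.
So $\tilde x$ is induced from a representation $\rho$ of $H_x$ on $M$ which agrees with $\tau$ on $G$.

Let $u=\lambda\eta\in\cA$ fix $\tilde x$.
Then $\eta$ stabilizes the $H$-orbit of $x$, so $\eta\in E_x$.
By the Clifford correspondence, $\rho\circ u$ is equivalent to $\rho$, hence to $\tau(\eta)\rho\,\tau(\eta)^{-1}$.
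Since $\rho\circ u$ and $\tau(\eta)\rho\,\tau(\eta)^{-1}$ agree on $G$, they are equal by Schur's lemma.
Therefore $h\otimes m\mapsto u(h)\otimes\tau(\eta)m$ defines an action of $\cA_{\tilde x}$ on $kH\otimes_{kH_x}M$.
This is the required extension.
\end{proof}

\section{Actions of automorphisms on weights}\label{s:weight}

In this section $\ell\nmid|D|$.
Then $\ell=2$ occurs only in type $\ty E_6$, so Lemma~\ref{l:span} applies.
By Corollary~\ref{c:hypo}, $\C X_s\cong\C Y_s$, and $\sigma$ acts trivially on both sets.

\subsection{Centralizers of type $\ty A_2^3$}

\begin{lemma}\label{l:E6}
In case (d), an element of $X_s$ or $Y_s$ which is fixed by a $3$-cycle $\pi\in A^+$ is fixed by $A^+$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:span} and Conlon's theorem, $X_s\cong\cU$ as $\fS_3$-sets, which gives the assertion for $X_s$.
It also shows that $|Y_s|=27$, $|Y_s^\pi|=3$ and $|Y_s^\tau|=9$ for a transposition $\tau$.

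Here $\phi=1$.
So $G=\ty E_6^\varepsilon(q)$ with $\varepsilon q\equiv1\pmod3$, and the centralizer of $\ts$ has rational type $\ty A_2^\varepsilon(q)^3$.
For $v_0\in\fS_3$ and $v=(v_0,v_0,v_0)\in W^\circ$, let $(\mathbf T_v,\theta_v)$ be the corresponding maximal torus and $\ell'$-character.
The class of this pair is $A^+$-stable.
Put $T_v=\mathbf T_v\cap H$ and $Q_v=O_\ell(T_v)$, and let $N_v$ be the stabilizer of $\theta_v$ in $N_H(\mathbf T_v)$.
Then $W_v:=N_v/T_v=C_{\fS_3}(v_0)^3$, and $A^+$ permutes the three factors.

We use only the following choices:
\begin{compactitem}
\item $v_0=1$, if $\ell\mid q-\varepsilon$;
\item $v_0$ a $3$-cycle, if $\ell\mid q^2+\varepsilon q+1$;
\item $v_0$ a transposition, if $\ell=2$ and $4\mid q+\varepsilon$.
\end{compactitem}
The subsystem $\ty A_2^3$ has index $3$ in the root lattice, and $\ell\neq3$.
So $Q_v$ is the direct product of the Sylow $\ell$-subgroups of three maximal tori of $\SL_3^\varepsilon(q)$.
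On at least one factor, any root of $\bG$ restricts to a root of $\SL_3$ or to a weight of the natural module or its dual.
For the above choices, none of these is trivial on the Sylow subgroup.
Hence $C^\circ_{\tbG}(Q_v)=\mathbf T_v$ and $N_H(Q_v)=N_H(\mathbf T_v)$.
By \cite[Theorem~4.14]{BDR17}, the blocks of this group over $\theta_v$ induce to blocks in $\cE_\ell(\tG,\ts)$.

(1) Assume $\ell\geqslant5$, and let $d$ be the order of $\varepsilon q$ modulo $\ell$.
All characters in $\cU$ are uniform, so Jordan decomposition commutes with Lusztig induction for them.
By \cite[Theorem~4.1]{CE99} and \cite[Theorem~A]{KM15}, the blocks partition $\cU$ according to the triple of $d$-cores.

If $d\notin\{1,3\}$, at most two partitions of $3$ share a $d$-core.
A $\pi$-stable block $b$ has a constant triple of cores.
So it is $A^+$-stable, and $\cU\cap\Irr(b)$ is unsigned.
Then $\cW(b)$ is unsigned too, and we are done.

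If $d\in\{1,3\}$, there is a single block.
Take $v_0$ of order $d$.
As $W_v$ is an $\ell'$-group, Brauer's first main theorem shows that this block has the abelian defect group $Q_v$.
Thus $Y_s$ is identified with $\IBr(N_v\mid\theta_v)$.
The group $W_v$ has $27$ classes, so all of them are regular for the factor set of $\theta_v$.
Since $W_v$ has abelian Sylow subgroups, $\theta_v$ extends to $N_v$.

The extensions form a torsor under $\Hom(W_v,k^\times)$.
As a $\langle\pi\rangle$-module this group is induced from the trivial subgroup, so there is a $\pi$-invariant extension $\tilde\theta$.
Then $\tau$ sends $\tilde\theta$ to $\tilde\theta\cdot(\nu,\nu,\nu)$ for a linear character $\nu$ of $C_{\fS_3}(v_0)$.
Label $Y_s$ by $\Irr(W_v)$ using $\tilde\theta$.
A suitable transposition $\tau$ acts by
$$(\mu_1,\mu_2,\mu_3)\mapsto(\mu_2\nu,\mu_1\nu,\mu_3\nu).$$
If $\nu\neq1$, this map has at most three fixed points, whereas $|Y_s^\tau|=9$.
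So $\nu=1$, and $A^+$ simply permutes the three entries.

(2) Assume $\ell=2$.
Since $|Y_s^\pi|=3$, it suffices to find two weights fixed by $A^+$.

Take $v=1$.
The Schur multiplier of $W_1=\fS_3^3$ is a $2$-group, so $\theta_1$ extends to $N_1$ as a Brauer character.
Also $W_1$ has a unique character of defect zero.
So there is a unique weight $(Q_1,\psi)$ over $\theta_1$, and its class is fixed by $A^+$.

For the second weight, take $v_0=1$ if $4\mid q-\varepsilon$, and a transposition otherwise.
Let $R$ be a Sylow $2$-subgroup of $N_v$.
Then $R/Q_v\cong C_2^3$ acts factorwise on $Q_v$, and in each factor the fixed points have index at least $4$.
An abelian subgroup of $R$ whose image in $R/Q_v$ has rank $r$ therefore has order at most $2^r4^{-r}|Q_v|$.
So $Q_v$ is characteristic in $R$, and $N_H(R)\leqslant N_H(\mathbf T_v)$.

Let $T'$ be the centralizer of $R$ in the odd part of $T_v$.
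The restriction $\theta'$ of $\theta_v$ to $T'$ is its Glauberman correspondent.
Since $R/Q_v$ is self-normalizing in $W_v$, the stabilizer of $\theta'$ in $N_H(R)$ is $R\times T'$.
Inducing $1\times\theta'$ to $N_H(R)$ gives a weight whose block in $N_H(\mathbf T_v)$ lies over $\theta_v$.
Its class lies in $Y_s$ and depends only on the class of $(\mathbf T_v,\theta_v)$, so it is fixed by $A^+$.
It differs from the first one, because $|R|>|Q_v|\geqslant|Q_1|$.
\end{proof}

\subsection{Fixed points of arbitrary subgroups}

\begin{proposition}\label{p:marks}
Let $b$ be a block in $\cE_\ell(\tG,\ts)$ and let $U\leqslant\cA_b$.
Then $|\IBr(b)^U|=|\cW(b)^U|$.
\end{proposition}

\begin{proof}
We find one element $g\in\cA_s$ such that $\cZ^U=\cZ^g$ for both $\cZ=X_s$ and $\cZ=Y_s$.
This suffices.
If $g$ stabilizes $b$, Corollary~\ref{c:hypo}(1) applies, and otherwise both numbers are zero.

As $\sigma$ acts trivially, we may assume that $U\leqslant A^+$ and that $U$ acts through a non-cyclic group.
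This excludes (a).
In case (b), both sets are unsigned by Lemma~\ref{l:span}, so a $3$-cycle serves as $g$.
In case (d), a $3$-cycle serves by Lemma~\ref{l:E6}.

In case (c), Lemma~\ref{l:span} and Conlon's theorem give $|X_s^V|=|X_s^{\gamma_1\gamma_2}|$.
By Lemma~\ref{l:ext} and Proposition~\ref{p:pairs},
$$|X_s^V|\leqslant|Y_s^V|\leqslant|Y_s^{\gamma_1\gamma_2}|=|X_s^{\gamma_1\gamma_2}|=|X_s^V|.$$
Hence $\cZ^{\gamma_1\gamma_2}=\cZ^V$ for both sets, which settles $U=V$.

Let $U$ be any other non-cyclic subgroup of the group $\Dih\geqslant V$.
Then $U$ contains $\gamma_1\gamma_2$ and $UV=\Dih$.
So $\cZ^U=\cZ^{\Dih}=\cZ^g$ for $g\in\Dih$ of order $4$.

Finally let $A^+=\fS_4$.
Its $2$-subgroups have been treated, up to conjugacy.
For $U\cong\fS_3$ both sets are unsigned, since $\cU$ is.
The remaining subgroups contain the normal four-group.
A point fixed by that group is fixed by all conjugates of $V$, hence by $\fS_4$.
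So a $4$-cycle serves as $g$.
\end{proof}

\section{Equivariance of the bijections}\label{s:equi}

We first descend from $H$ to $G$.

\begin{lemma}\label{l:descent}
Suppose that $\ell\nmid|D|$ and that a block $\tilde b$ of $H$ is good in $\widehat H\rtimes\cA$.
Then the blocks of $G$ covered by $\tilde b$ are good.
\end{lemma}

\begin{proof}
Put $\Gamma=H\rtimes E$.
It induces all automorphisms of $G$.

To a pair $(Q,\psi)$ of $H$ we attach the module $\widetilde M=\Ind_{N_H(Q)}^H\psi$, graded by the conjugates of $Q$.
It is simple as a graded module and determines the class of the pair.
Induction turns an associated projective representation $\cP$ into a graded one on $\widetilde M$, with the same factor set.
Then $\omega_\cP(c)$ is the scalar by which the degree-preserving part of $c$ acts.
The same applies to pairs of $G$.
By Clifford theory, the $\cA$-orbits of Brauer characters or weights of $H$ correspond to the $\Gamma$-orbits of those of $G$.

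Let $\tilde x\approx\tilde y$ be matched by the given bijection, with stabilizer $U\leqslant\cA$.
By Lemma~\ref{l:ext}, the relation is realized by extensions.
Let $\widetilde M$ be the module of $\tilde x$ or of $\tilde y$.
Write $\rho$ for the action of $kH$ and $T$ for that of $U$, so that $T(u)\rho(h)T(u)^{-1}=\rho(u(h))$.
Put $\Lambda_U=\Lambda\cap U$, and let $E_U$ be the image of $U$ in $E$.

The graded $G$-endomorphisms of $\widetilde M$ decompose into eigenspaces under $H/G$, and so have basis $T(\Lambda_U)$.
Thus the eigenspaces of $\Lambda_U$ are pairwise non-isomorphic simple graded $G$-modules, one for each character of $\Lambda_U$.
Let $M$ be the space of $\Lambda_U$-fixed vectors.
It is $T(U)$-stable, and its stabilizer in $\Gamma$ is $H_0\rtimes E_U$, where $H_0=\bigcap_{\lambda\in\Lambda_U}\ker\lambda$.

For $\eta\in E_U$ choose $u_\eta=\lambda_\eta\eta\in U$, and put
$$\cP(h\eta)=\rho(h)T(u_\eta)|_M\qquad(h\in H_0).$$
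This is a projective representation associated with $M$.
Its factor set $\alpha(h\eta,h'\eta')=\lambda_\eta(\eta(h'))$ depends only on $U$.

Let $c\eta$, with $c\in kH_0$, commute with $G$ and be supported on one coset of $G$.
Decomposing under conjugation by $H/G$, we can write $c=\sum_{\lambda\in\Lambda}c_\lambda$, where $c_\lambda\lambda\eta\in kH\rtimes\cA$ commutes with $H$.
If $\lambda\eta\notin U$, the degree-preserving part of $\rho(c_\lambda)T(u_\eta)$ is a homomorphism between non-isomorphic twists of $\widetilde M$.
So it vanishes.
If $\lambda\eta\in U$, then $T(u_\eta)$ and $T(\lambda\eta)$ agree on $M$.
Therefore
$$\omega_\cP(c\eta)=\sum_{\lambda:\ \lambda\eta\in U}\omega_T(c_\lambda\lambda\eta).$$
The right side is the same for $\tilde x$ and $\tilde y$.

So the two modules $M$ define a Brauer character $x$ and a weight $y$ of $G$ with $x\approx y$.
In particular they have the same stabilizer and lie in the same block.
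Do this for one $\tilde x$ in each $\cA_{\tilde b}$-orbit on $\IBr(\tilde b)$, and extend $x\mapsto y$ equivariantly under $\Gamma$.
\end{proof}

\begin{proposition}\label{p:qi}
Let $G$ be as in \S\ref{ss:lie} and let $b$ be a block in $\cE_\ell(G,s)$, where $s$ is quasi-isolated or $q=2$.
Then $b$ and the block of $G/O_\ell(G)$ that it dominates are good.
\end{proposition}

\begin{proof}
(1) Assume $\ell\nmid|D|$, so that $O_\ell(G)=1$.
Let $\tilde b$ be a block in $\cE_\ell(\tG,\ts)$ covering $b$.
Then $\cA_{\tilde b}=\langle\sigma\rangle A^+_{\tilde b}$.
By Lemmas~\ref{l:stab}, \ref{l:span} and~\ref{l:ext} and Proposition~\ref{p:marks}, the hypotheses of Proposition~\ref{p:crit} hold for $\tilde b$.
Now apply Lemma~\ref{l:descent}.

(2) Assume $\ell\mid|D|$.
Then $D$ and $Z(G)$ are $\ell$-groups, and it suffices to treat $S=G/Z(G)$.
The group $\Out(S)$ is $\ell$-hypoelementary, so that Corollary~\ref{c:hypo}(3) applies, except in two cases:
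\begin{compactitem}
\item $G=\ty E_6(q)$ and $\ell=3$, where $s^2=1$;
\item $G=\ty D_4(q)$ and $\ell=2$, where $s=1$.
\end{compactitem}
Let $X$ and $Y$ be the sets of Brauer characters and of classes of weights of $\cE_\ell(G,s)$, viewed as those of $S$.

In Lemma~\ref{l:stab} choose $\sigma=\pm F_p$ with $\pm p\equiv1\pmod3$ in the first case, and $\sigma=F_p$ in the second.
The image $\bar\sigma$ of $\sigma$ in $E$ is central in $\Out(S)$, and $\Out(S)=\langle\bar\sigma\rangle(D\rtimes\Pi)$.
Here $D\rtimes\Pi$ is $\fS_3$ or $\fS_4$ respectively.
By Lemma~\ref{l:span}, $\bar\sigma$ stabilizes every $D$-orbit in $X$.
By Theorem~\ref{t:FW} it fixes a point in each, and so it acts trivially on $X$.
As $D$ is an $\ell$-group, Theorem~\ref{t:FW} and \cite[(8.11), (8.29)]{Na98} show that each $x\in X$ extends to its stabilizer in $\Aut(S)$.

By Proposition~\ref{p:crit}, it remains to compare the numbers of fixed points.
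In the first case Corollary~\ref{c:hypo}(2) does this, as $\fS_3$ is $3$-hypoelementary.

In the second case, the only subgroups of $\fS_4$ that are not $2$-hypoelementary are $\fS_4$ and the conjugates of $\Pi=\fS_3$.
The unipotent characters form an unsigned $\Pi$-set.
By Lemma~\ref{l:span} the orbit set $X/D$ is unsigned, and by Corollary~\ref{c:hypo}(1) so is $Y/D$.

Let $z\in X\cup Y$ be fixed by a $3$-cycle $\pi\in\Pi$.
Its $D$-orbit is then $\Pi$-stable, and has length $1$ or $4$.
In both cases $z$ is the only point of the orbit fixed by $\pi$, so $z$ is fixed by $\Pi$.
Thus $\Pi$ and $\fS_4$ have the same fixed points as the $2$-hypoelementary groups $\langle\pi\rangle$ and $D\langle\pi\rangle$ respectively.
Corollary~\ref{c:hypo}(2) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Let $S$ be a non-abelian simple group.
If $\Out(S)$ is cyclic, Corollary~\ref{c:hypo}(3) shows that all blocks of all covering groups of $S$ are good.
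Groups of Lie type in characteristic $\ell$ are covered by \cite[Theorem~C]{Sp13}.
Groups of type $\ty A$, including the alternating group of degree $6$, are covered by \cite{FLZ23}.
By the classification of finite simple groups, we may assume that $S=G/Z(G)$ with $G$ as in \S\ref{ss:lie}.

Each group $K$ in Theorem~\ref{t:FLZ} has type $\ty A$, or has cyclic outer automorphism group, or is covered by Proposition~\ref{p:qi}.
So that theorem gives the result when $G$ is the universal covering group of $S$.

There remain $S=\ty D_4(2)$ and $S={}^2\ty E_6(2)$, with $\ell$ odd.
The universal covering group is an extension of $G$ by a central four-group, whose involutions are permuted transitively by $\Out(S)\cong\fS_3$.
A block over a non-trivial character of this four-group has a stabilizer of order at most $2$ in $\Out(S)$.
It is good by Corollary~\ref{c:hypo}(3).
The other blocks are inflated from $G/O_\ell(G)$, and they are good by Proposition~\ref{p:qi}, as $q=2$.
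\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
By \cite{OA26}, Theorem~\ref{main1} and the remarks on central subgroups in \S\ref{ss:iso}, all blocks of all covering groups of non-abelian simple groups are good.
By \cite[Theorem~C]{MRR26}, this implies that all blocks of all finite groups are good.
For the last assertion, take $\Gamma=G\rtimes\Aut(G)$ and choose one block in each orbit.
\end{proof}

\begin{remark}
By \cite[Theorem~D]{MRR26}, Theorem~\ref{main2} also proves Navarro's conjecture unifying the weight conjecture with the Glauberman correspondence.
The Galois refinement of the weight conjecture is not addressed here, since Section~\ref{s:count} uses only automorphisms that can be realized inside finite groups.
\end{remark}

\end{document}
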